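\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[margin=0.95in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Pj}{\mathbb P}
\newcommand{\bL}{\mathbb L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cY}{\mathcal Y}
\newcommand{\tU}{\widetilde U}
\newcommand{\Db}{\mathrm D^{\mathrm b}}
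\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\MF}{MF}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Res}{Res}

\title[Stability conditions on Fukaya categories]
{Stability conditions on Fukaya categories of Calabi--Yau hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the Fukaya category of every smooth Calabi--Yau hypersurface
of dimension at least three in projective space has a Bridgeland stability
condition whose central charge is the period of the holomorphic volume form.
For these manifolds, which include all smooth quintic threefolds, this is
the existence statement in the conjecture of Douglas, Bridgeland, and Joyce.
The conditions form a holomorphic family over the universal cover of the
entire space of smooth hypersurfaces. They have the support property and a
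mass--Hom bound, so semistable branes have proper moduli spaces.
\end{abstract}

\maketitle

\section{Introduction}

Let $f$ be a complex form of degree $N$ in $N$ variables whose zero locus
$X_f\subset\Pj^{N-1}$ is smooth. Then $X=X_f$ is a Calabi--Yau manifold of
dimension $n=N-2$, with holomorphic volume form
\[
 \Omega_f=\Res\frac{\Omega_0}{f},\qquad
 \Omega_0=\sum_j(-1)^{j-1}u_j\,du_1\wedge\cdots\wedge\widehat{du_j}
 \wedge\cdots\wedge du_N .
\]
Rescaling $f$ produces all holomorphic volume forms on $X$.
A K\"ahler form determines the split-closed derived Fukaya category
$\cF(X)$, a triangulated category over the Novikov field $\Lambda$.

A grading of a Lagrangian $L$ is a real function $\phi_L$ such that
$e^{-i\pi\phi_L}\Omega_f|_L$ is a real volume form. This form orients $L$.
As in~\cite{Joyce}, the shift $[1]$ adds $1$ to $\phi_L$. The class $[L]$
of a brane is its fundamental class times the rank of its local system.

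The category $\cF(X)$ is a symplectic invariant, so it does not change
when $f$ moves. Following Douglas~\cite{Douglas} and
Thomas--Yau~\cite{TY}, Bridgeland~\cite{BrSpaces} and
Joyce~\cite[Conjecture~3.2]{Joyce} conjectured that the complex structure
is recorded by a stability condition of the following kind.

\begin{definition}
A stability condition $\sigma=(Z,\cP)$ on $\cF(X)$ has \emph{period
charge} $\Omega$ if $Z(L)=\int_{[L]}\Omega$ for every Lagrangian brane $L$.
\end{definition}

Let $U$ be the space of forms $f$ with $X_f$ smooth, and let $\tU$ be its
universal cover, based at the Fermat form $F=\sum_ju_j^N$. Over $\tU$,
symplectic parallel transport identifies $\cF(X_f)$ with $\cF(X_F)$.

\begin{theorem}\label{thm:main}
Let $X\subset\Pj^{N-1}$, $N\ge5$, be a smooth hypersurface of degree $N$,
with any K\"ahler form and any holomorphic volume form $\Omega$.
Then $\cF(X)$ has a Bridgeland stability condition $\sigma$ with period
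charge $\Omega$. It has the support property with respect to a numerical
class map $K_0(\cF(X))\to H_n(X,\Q)$ extending $L\mapsto[L]$.
Each object $A$ has a constant $C_A$ such that
\begin{equation}\label{eq:masshom}
 \sum_{m\in\Z}\dim\Hom(A,E[m])\le C_A\,m_\sigma(E)\qquad\text{for all }E,
\end{equation}
where $m_\sigma$ is the mass. These conditions can be chosen to form a
holomorphic map
\[
 \tU\longrightarrow\Stab(\cF(X_F)),\qquad f\longmapsto\sigma_f,
\]
where $\sigma_f$ has period charge $\Omega_f$.
\end{theorem}

The Fukaya category enters through Sheridan's homological mirror symmetry
theorem~\cite{ShCY}, and $\cF(X)$ means the category of that theorem.
We state it in Section~\ref{sec:fukaya}, with the foundational properties
of Fukaya categories that it uses. Theorem~\ref{thm:mirror} is the mirror
statement and involves no Floer theory. For $N=5$ it gives stability
conditions on a very general mirror quintic orbifold over its whole
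$101$-dimensional stringy K\"ahler moduli space.

\begin{corollary}\label{cor:moduli}
For $\sigma$ as in Theorem~\ref{thm:main}, the semistable objects of
$\cF(X)$ with a given numerical class and phase form an algebraic stack of
finite type over $\Lambda$, which has a proper good moduli space.
\end{corollary}

Joyce's conjecture also predicts that the semistable objects are the
special Lagrangians, possibly singular. We do not address this analytic
part. We also do not prove that $\sigma$ is independent of two choices in
the construction: a path from $F$ to $f$, and a field isomorphism in
Section~\ref{sec:mirror}.

For K3 surfaces, stability conditions with period charges come from
Bridgeland's theorem~\cite{BrK3} wherever homological mirror symmetry is
known; see~\cite{Seidel,SS} and Stoppa's recent paper~\cite{Stoppa}.
Haiden--Katzarkov--Kontsevich~\cite{HKK} treat flat surfaces, and
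Bridgeland--Smith~\cite{BS,Smith} treat certain noncompact threefolds
fibered over curves. Fan~\cite{Fan} studies products.
Kapota--Solomon~\cite{KapSol} propose a general geometric construction.
It depends on conjectures about a flow of Lagrangians, which they verify
for the two-torus.

For the quintic, earlier methods reach special regions of the moduli
space. Li's theorem~\cite{Li} gives stability conditions on the mirror
threefold, and the manuscript~\cite{OAI} asserts that their charges can be
prescribed at sufficiently large volume. This is the region mirror to a
maximal degeneration of $X$. Aravena--Liu--Tevelev~\cite{ALT} construct
Gepner-type conditions on tensor products of type~$A$ quiver categories
and transfer them to matrix factorizations. Their charge on the tensor
product corresponds to the single point $f=F$. Bridgeland's deformation
theorem moves such conditions a short distance. To reach every smooth
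hypersurface, one needs an a priori bound for the constant in the support
property.

We prove Theorem~\ref{thm:main} in three steps. First we construct
stability conditions on $\Db(A_{N-1})^{\otimes N}$ whose charges are the
integrals $\int e^{-f}du$. We add a linear term $s\,\xi\cdot u$ to $f$.
For large $|s|$, Lefschetz thimbles give exceptional collections from which
the stability conditions can be glued explicitly. A maximum principle then
bounds the support constant at $s=0$ by its values on a large circle.
The use of thimble asymptotics follows Halpern-Leistner's
program~\cite{HL}. The proof of the maximum principle is a form of the split
attractor flow of Denef~\cite{Denef} and Kontsevich--Soibelman~\cite{KS}.
For the quiver $A_2$, oscillatory charges appear in~\cite{BQS}.

Next, as in~\cite[Section~4]{ALT}, we apply the Thom--Sebastiani theorem
and change the grading by a finite group. This carries the entire family to
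the Fermat member of the mirror pencil. Semistable reduction carries it to
the geometric generic member.

Finally, Sheridan's theorem identifies the derived category of the generic
member with $\cF(X)$. We compute the periods of his Lagrangian spheres and
find that they are the oscillatory integrals of the first step.

\section{Generalities on stability manifolds}

\subsection{Stability conditions and lifts}

Let $\cT$ be a triangulated category and $v:K_0(\cT)\to\Gamma$ a
homomorphism to a lattice with a Euclidean norm. Our stability conditions
$\sigma=(Z,\cP)$ have charges $Z\in\Hom(\Gamma,\C)$ and satisfy the support
property: the number
\[
 C(\sigma)=\sup\{\|v(E)\|/|Z(E)|:E\text{ semistable}\}
\]
is finite. Semistable objects are nonzero by convention. The mass
$m_\sigma(E)$ is the sum of $|Z|$ over the Harder--Narasimhan (HN) factors
of $E$. We call~\eqref{eq:masshom} a \emph{mass--Hom bound}.
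We say that $\sigma$ is of \emph{Gepner type} $(\Phi,a)$ if the
autoequivalence $\Phi$ multiplies $Z$ by $e^{i\pi a}$ and takes each
$\cP(\phi)$ to $\cP(\phi+a)$. We use the following facts.

\begin{enumerate}
\item[(S1)] $\Stab(\cT)$ is a Hausdorff complex manifold and
$\sigma\mapsto Z$ is a local isomorphism. Along a convergent sequence, the
extreme HN phases and $\log m_\sigma(E)$ converge uniformly in
$E$~\cite{Br}. There is a continuous section through $\sigma$ over the ball
$\|W-Z\|<1/C(\sigma)$, and $C\le2C(\sigma)$ on this section over the ball of
half the radius. This is \cite[Theorem~1.2]{Bayer} for the quadratic form
$C(\sigma)^2|Z|^2-\|\cdot\|^2$.
\item[(S2)] Two stability conditions with equal charges are equal if
$\cP((a,a+1])\subset\cP'((a-1,a+2])$ for some
$a$~\cite[Proposition~4.2]{CP}.
\item[(S3)] For a triangle $A\to E\to B$ one has
$m_\sigma(E)\le m_\sigma(A)+m_\sigma(B)$; see
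\cite[Proposition~3.3]{Ikeda} and~\cite{HLR2}.
\end{enumerate}

A \emph{lift} of a continuous family of charges is a continuous family of
stability conditions with those charges. By (S1), two lifts over a connected
space are equal if they agree at one point. We refer to this as
\emph{uniqueness of lifts}. The next lemma is standard.

\begin{lemma}\label{lem:walls}
The set of $\sigma$ having a semistable object of a fixed class is closed.
A $\sigma$-stable object is semistable for all conditions near $\sigma$.
\end{lemma}

\begin{proof}
Semistable objects of bounded mass have finitely many classes. Hence,
given $\sigma$, $\phi$, and a bound on the mass, every object of
$\cP((\phi-\epsilon,\phi+\epsilon))$ obeying this bound lies in $\cP(\phi)$
once $\epsilon$ is small.

Let $\sigma_k\to\sigma$, and let $E_k$ be $\sigma_k$-semistable of a fixed
class. After even shifts and passage to a subsequence, their phases converge
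to some $\phi$. Then $E_k\in\cP(\phi)$ for large $k$. Likewise, if
$E\in\cP(\phi)$, its HN factors for a nearby condition lie in $\cP(\phi)$.
If $E$ is simple in $\cP(\phi)$, there is only one such factor.
\end{proof}

\subsection{A maximum principle}

Let $D\subset\C$ be a closed disc.

\begin{proposition}\label{prop:max}
Let $(\sigma_s)_{s\in D}$ be a lift of charges $Z_s$ that are holomorphic in
the interior of $D$. Then $\sup_DC(\sigma_s)=\sup_{\partial D}C(\sigma_s)$.
\end{proposition}

\begin{proof}
We may assume that no function $Z_s(\gamma)$, $\gamma\in\Gamma$, is a
nonzero constant. Indeed, multiply $Z_s$ by $e^{\epsilon s}$ using the
$\C$-action. The assumption then holds for all but countably many
$\epsilon$, and we can let $\epsilon\to0$ at the end.

Let $E$ be $\sigma_{s_0}$-semistable, and put $c=\|v(E)\|/|Z_{s_0}(E)|$.
Consider the pairs $(s,\gamma)\in D\times\Gamma$ such that $\gamma$ is the
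class of a $\sigma_s$-semistable object and
\[
 |Z_s(\gamma)|\le|Z_{s_0}(E)|,\qquad \|\gamma\|\ge c\,|Z_s(\gamma)|.
\]
By (S1), $C(\sigma_s)$ is bounded on $D$, so finitely many $\gamma$ occur.
By Lemma~\ref{lem:walls}, the pairs form a nonempty compact set. Choose one
minimizing $|Z_s(\gamma)|$, and a $\sigma_s$-semistable object $A$ of class
$\gamma$.

The stable factors $A_j$ of $A$ satisfy
$\sum\|v(A_j)\|\ge\|\gamma\|\ge c\sum|Z_s(A_j)|$.
Thus some $(s,v(A_j))$ is one of our pairs, and minimality forces $A$ to be
stable. Suppose that $s$ is an interior point. By the open mapping theorem,
there are points $s'$ arbitrarily near $s$ with
$|Z_{s'}(\gamma)|<|Z_s(\gamma)|$. Since $A$ remains semistable at $s'$,
this contradicts minimality. Hence $s\in\partial D$, and
$C(\sigma_s)\ge c$.
\end{proof}

\begin{proposition}\label{prop:fill}
Let $P$ be a compact, connected, locally connected metric space. Let
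$Z_{p,s}$ be a continuous family of charges over $P\times D$, holomorphic in
$s$ in the interior of $D$. If a lift over $P\times\partial D$ extends over
one disc $\{p_0\}\times D$, then it extends over $P\times D$.
\end{proposition}

\begin{proof}
Let $c$ bound $C(\sigma)$ over $P\times\partial D$. Cover $P$ by connected
open sets $O$ such that $\|Z_{p,s}-Z_{p',s}\|<1/(2c)$ for all $p,p'\in O$
and $s\in D$. Suppose that the lift extends over $\{p\}\times D$ for one
$p\in O$. Proposition~\ref{prop:max} gives $C(\sigma_{p,s})\le c$ for all
$s$. We may therefore evaluate the section (S1) through $\sigma_{p,s}$ at
$Z_{p',s}$. Sections through nearby points agree on the convex intersection
of their domains, so this is a continuous lift over $O\times D$. By
uniqueness, it agrees with the given lift over $O\times\partial D$.
Since $P$ is connected, we reach every $O$ in this way, and the extensions
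glue by uniqueness.
\end{proof}

\subsection{Exceptional collections}

Now let $\cT$ be the bounded derived category of a finite-dimensional
$\C$-algebra, with a full exceptional collection $E=(E_1,\ldots,E_\mu)$.
Thus $\Hom^\bullet(E_i,E_j)=0$ for $i>j$. Take $\Gamma=K_0(\cT)$.

For $w\in\C^\mu$, put $\phi_i=\Im w_i/\pi$. A \emph{cut} for $w$ is a real
number $a$ such that every $\phi_i-a$ has distance greater than $1/(4\mu)$
from $\Z$. Cuts exist, since we can arrange distances at least $1/(2\mu)$.
Given a cut, define $p_i\in\Z$ by $a<\phi_i+p_i<a+1$, and let $\cV(E,w,a)$
be the extension closure of the objects $E_i[m]$ with $m\ge p_i$.

\begin{definition}
A stability condition is \emph{glued from} $(E,w)$ if $Z(E_i)=e^{w_i}$ for
all $i$ and $\cP((a,\infty))=\cV(E,w,a)$ for some cut $a$.
\end{definition}

The t-structures below are instances of gluing in the sense
of~\cite{BBD,Bez}.

\begin{lemma}\label{lem:chart}
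At most one stability condition $\sigma(E,w)$ is glued from $(E,w)$.
There is a constant $b$, depending only on $E$, such that $\sigma(E,w)$
exists and is continuous in $w$ on the set
\[
 \cW(E)=\{w:\ \Re(w_i-w_j)>b\ \text{ or }\ \Im(w_i-w_j)>b
 \ \text{ for each pair }i>j\}.
\]
\end{lemma}

\begin{proof}
Suppose that $\sigma$ and $\sigma'$ are glued using cuts $a$ and $a'$.
We may assume $a\le a'<a+1$. Then
$\cV(E,w,a)[1]\subset\cV(E,w,a')\subset\cV(E,w,a)$, so
$\cP((a,a+1])\subset\cP'((a'-1,a'+1])$. By (S2), $\sigma=\sigma'$.

For existence, fix a cut and write $\cV=\cV(E,w,a)$. Start with
$A=E_i[p_i]$. For $j=i-1,\ldots,1$ in turn, replace $A$ by the cone of the
evaluation map
\[
 \bigoplus_{m\ge p_j}\Hom(E_j[m],A)\otimes E_j[m]\longrightarrow A.
\]
This kills $\Hom(E_j[m],A)$ for $m\ge p_j$ and does not change
$\Hom^\bullet(E_l,A)$ for $l>j$. Call the result $S_i$. There is a triangle
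$E_i[p_i]\to S_i\to K_i$, where $K_i$ is an iterated extension of objects
$E_j[m]$ with $j<i$ and $m>p_j$. By induction on the steps, the number of
these factors and the differences $|m-p_i|$ are bounded by a constant $b_0$
depending only on $E$.

For $m\ge p_j$, the space $\Hom(E_j[m],S_i)$ is $\C$ if $(j,m)=(i,p_i)$ and
is zero otherwise. Using the triangle for $S_j$, we find that for $m\ge0$
the space $\Hom(S_j[m],S_i)$ is $\C$ if $(j,m)=(i,0)$ and is zero otherwise.
The $S_i$ generate $\cT$, so they form a simple-minded collection. They are
therefore the simple objects of a bounded heart $\cA$ of finite
length~\cite{KY}. The triangles show, by induction on $i$, that the aisle
of $\cA$ is $\cV$.

Take $b>\pi b_0$ with $b_0e^{-b}<\sin(\pi/(4\mu))$. If $E_j[m]$ occurs in
$K_i$, then $p_j<m\le p_i+b_0$, so $\phi_i-\phi_j<b_0$. For $w\in\cW(E)$
this forces $\Re(w_i-w_j)>b$. Consequently
\[
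 |Z(S_i)-Z(E_i[p_i])|\le b_0e^{-b}|Z(E_i)|,
\]
and $e^{-i\pi a}Z(S_i)$ lies in the open upper half-plane. Thus $Z$ defines
a stability condition with $\cP((a,a+1])=\cA$. It has the support property
because $\cA$ has finite length and finitely many simple objects. The same
cut and heart serve for all nearby $w$, which gives continuity.
\end{proof}

Call $(E,w)$ \emph{separated} if $\Hom(E_i,E_j[m])\ne0$ with $i\ne j$
implies $\phi_j+m>\phi_i+1$. By the K\"unneth formula, an external product
$(E_i\boxtimes E'_j,\,w_i+w'_j)$ of separated collections is separated.
The following is an elementary case of the gluing in~\cite{Macri,CP}.

\begin{lemma}\label{lem:product}
Let $(E,w)$ be separated, and let $\sigma=(Z,\cP)$ be a stability condition
on the bounded derived category $\cQ$ of an acyclic quiver. Then
\[
 Z'(E_i\boxtimes A)=e^{w_i}Z(A),\qquad
 \cP'(\phi)=\bigoplus_iE_i\boxtimes\cP(\phi-\phi_i)
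\]
define a stability condition on $\cT\otimes\cQ$, continuous in $\sigma$.
In particular, $\sigma(E,w)$ exists, and its stable objects are the
$E_i[m]$, with phases $\phi_i+m$.
\end{lemma}

\begin{proof}
The subcategories $E_i\boxtimes\cQ$ form a semiorthogonal decomposition.
A nonzero morphism between semistable objects of different components
raises the phase by more than $1$. This gives the required vanishing of
morphisms. Filter an object by the components and refine by the HN
filtrations for $\sigma$. If adjacent factors $A$ (first) and $B$ (second)
lie in different components and $\phi(A)\le\phi(B)$, then
$\Hom(B,A[1])=0$, so their extension splits. Exchanging such factors sorts
the filtration into an HN filtration. The support property and continuity
follow from the formulas. For the last assertion, take $\cQ=\Db(\C)$.
\end{proof}

\section{Stability with oscillatory charges}\label{sec:osc}

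In this section the degree $d\ge3$ and the number of variables $N\ge1$ are
independent. We write $U$ for the space of forms of degree $d$ with an
isolated critical point, $F=\sum_ju_j^d$, and $\zeta=e^{2\pi i/d}$.

Let $\cQ=\MF^{\mathrm{gr}}(x^d)\simeq\Db(A_{d-1})$, with grading shift
$\tau$ and residue field $k$. Put $\cT=\cQ^{\otimes N}$. Write $\tau_j$ for
the grading shift of the $j$th factor and
$k(\ell)=k(\ell_1)\boxtimes\cdots\boxtimes k(\ell_N)$ for $\ell\in\Z^N$.

The lattices $H_N(\C^N,\{\Re f>0\};\Z)$ have rank $\mu=(d-1)^N$ and form a
local system on $U$. Over $\tU$ we identify them with the fiber $\Gamma$ at
$F$. Each class is represented by the infinite cone on a cycle in
$\{\Re f>0\}$. The integral
\[
 Z_{f,\xi}(\gamma)=\int_\gamma e^{-f(u)-\xi\cdot u}\,du_1\cdots du_N
\]
over this cone converges and is holomorphic in $(f,\xi)\in\tU\times\C^N$.
Put $Z_f=Z_{f,0}$.

In one variable, $\Gamma$ is generated by the cycles
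$\delta_j=\zeta^{j+1}\R_{\ge0}-\zeta^j\R_{\ge0}$, $j\in\Z/d$, with the single
relation $\sum\delta_j=0$. The classes of the $k(j)$ present $K_0(\cQ)$ in
the same way. In $N$ variables, $\Gamma$ is the $N$th tensor power of this
lattice~\cite{Pham65}. We therefore identify
\[
 K_0(\cT)=\Gamma,\qquad
 [k(\ell)]=\delta_\ell:=\delta_{\ell_1}\times\cdots\times\delta_{\ell_N}.
\]
The functor $\tau_j$ acts on $\Gamma$ by $u_j\mapsto\zeta u_j$.

\begin{theorem}\label{thm:osc}
The charges $Z_f$, $f\in\tU$, have a lift to $\Stab(\cT)$ whose members
satisfy a mass--Hom bound and are of Gepner type
$(\tau_1\cdots\tau_N,\,2N/d)$.
\end{theorem}

We construct lifts for large $\xi$, then over $\{F\}\times\C^N$, and prove
the theorem at the end of the section.

\subsection{Thimbles}

Multiplication by $e^{-\pi i/d}$ takes $\{\Re f>0\}$ to the disjoint set
$\{\Re f<0\}$. So the intersection number
$(e^{-\pi i/d}\alpha)\cdot\beta$ is defined, and it is constant over $\tU$.
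Up to a sign depending only on $N$, it is the Euler form:
\begin{equation}\label{eq:seifert}
 \chi(\alpha,\beta)=\pm(e^{-\pi i/d}\alpha)\cdot\beta .
\end{equation}
Indeed, both sides are multiplicative at $f=F$. In one variable, the only
nonzero values on the generators are $\chi(k(j),k(j))=1$ and
$\chi(k(j),k(j-1))=-1$. Correspondingly, the rotated arc
$e^{-\pi i/d}\delta_j$ crosses only $\delta_j$ and $\delta_{j-1}$, with
opposite signs.

Let $\cM\subset\tU\times\C^N$ be the open set where $h=f+\xi\cdot u$ has
$\mu$ distinct critical values. It is invariant under rescaling $\xi$ by
$\C^*$. Its fiber over each $f$ is Zariski open and nonempty, hence path
connected. To see that it is nonempty, note that the gradient map of $f$ is
finite of degree $\mu$. For general $\xi$ there are thus $\mu$ distinct
critical points $u^{(i)}(\xi)$. The critical values satisfy
$dc_i=u^{(i)}\cdot d\xi$, so no two of them agree identically.

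Fix $(f,\xi)\in\cM$. Call $\theta\in(0,\pi/2)$ \emph{admissible} if the
numbers $\Im(e^{i\theta}c_j)$ are distinct, and number the critical values
so that these numbers decrease. Let $\Delta_j\in\Gamma$ be the Lefschetz
thimble, with either orientation, over the ray $c_j+e^{-i\theta}\R_{\ge0}$.
We also write it as $\Delta_{c_j}$. The polynomial $h$ is a Morsification of
$f$ with no critical points at infinity, and classical
theory~\cite{Pham83,AGV} gives the following.

\begin{enumerate}
\item[(T1)] The $\Delta_j$ form a basis of $\Gamma$. It is locally constant
in $(f,\xi,\theta)$ while $\theta$ is admissible.
\item[(T2)] $\chi(\Delta_l,\Delta_j)=0$ for $l>j$.
\item[(T3)] Let $\theta_0$ be inadmissible, and write $c\prec c'$ if
$c'-c\in e^{-i\theta_0}\R_{>0}$. As $\theta$ crosses $\theta_0$, the class
$\Delta_c$ changes by an integer combination of the $\Delta_{c'}$ with
$c\prec c'$.
\item[(T4)] For $\rho\to+\infty$ and $\lambda=\rho^{d/(d-1)}$, locally
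uniformly in $(f,\xi)$,
\[
 Z_{f,\rho\xi}(\Delta_j)=\lambda^{N/d}\int_{\Delta_j}e^{-\lambda h}du
 =\lambda^{N/d-N/2}e^{-\lambda c_j}(a_j+o(1)),\qquad a_j\ne0.
\]
\end{enumerate}

Here (T3) is the Picard--Lefschetz formula and (T4) is the method of
steepest descent. To check the direction of (T2), use~\eqref{eq:seifert}.
The class $e^{-\pi i/d}\Delta_l$ is the thimble over a path that follows the
$l$th ray and then turns clockwise through $\pi$ along a large circle. The
rays with $j<l$ lie to the left of the $l$th ray, so this path misses them.

\subsection{Lifts for large linear terms}

\begin{definition}
Let $(f,\xi)\in\cM$, and let $\theta$ be admissible. A germ at
$\rho=+\infty$ of a lift of $Z_{f,\rho\xi}$ is \emph{$\theta$-adapted} if it
has the form $\sigma(E,w(\rho))$, where $E$ is a full exceptional collection
with $[E_j]=\Delta_j$ and $w_j(\rho)$ is a continuous logarithm of
$Z_{f,\rho\xi}(\Delta_j)$.
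\end{definition}

By (T4), any such logarithms satisfy
\begin{equation}\label{eq:logs}
 w_j(\rho)=-\lambda c_j+O(\log\lambda).
\end{equation}
Hence $\Im(e^{i\theta}(w_l-w_j))\to+\infty$ for $l>j$. Since $\sin\theta$
and $\cos\theta$ are positive, $w(\rho)\in\cW(E)$ for large $\rho$.

\begin{lemma}\label{lem:theta}
A germ that is $\theta$-adapted for one admissible $\theta$ is
$\theta$-adapted for all of them.
\end{lemma}

\begin{proof}
By (T1), it suffices to cross one inadmissible angle $\theta_0$, in either
direction. Group the critical values according to $\Im(e^{i\theta_0}c)$.
Each group is totally ordered by $\prec$ and occupies consecutive positions
in the collection, in this order or its reverse. Crossing $\theta_0$
reverses each group.

Let the germ be $\sigma(E,w)$ before the crossing. Let $E'_c$ be the
mutation of $E_c$ through the subcategory
$\langle E_{c'}:c\prec c'\rangle$, shifted so that it is isomorphic to $E_c$
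modulo this subcategory. This replaces each group by its dual collection, so
$E'$ is full and exceptional in the new order. The class of $E'_c$ is the
unique element of $\Delta_c+\operatorname{span}(\Delta_{c'}:c\prec c')$ that
is orthogonal to this span on the side required by the new order. By (T2)
and (T3), the new thimble has the same two properties. So the classes of
$E'$ are the new thimbles.

If $c\prec c'$, then $\Re c'>\Re c$ and $\Im c'<\Im c$. The first inequality
gives $Z(E'_c)/Z(E_c)\to1$, so we can choose logarithms with
$w'_c-w_c\to0$. For large $\rho$, the vectors $w$ and $w'$ have a common cut
$a$, with the same integers $p_c$. The second inequality
and~\eqref{eq:logs} give $p_c-p_{c'}\to+\infty$. Now $E'_c$ is an iterated
extension of $E_c$ and of fixed shifts of the $E_{c'}$ with $c\prec c'$.
Hence $E'_c[p_c]\in\cV(E,w,a)$ for large $\rho$. The same holds with $E$ and
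$E'$ exchanged. Thus $\cV(E,w,a)=\cV(E',w',a)$, and
$\sigma(E,w)=\sigma(E',w')$.
\end{proof}

From now on we call such a germ \emph{adapted}.

\begin{proposition}\label{prop:spread}
Let $y\mapsto(f_y,\xi_y)$ be a continuous map from a compact cube $I$ to
$\cM$. An adapted germ at one point of $I$ extends, for some $\rho_0$, to a
lift of $Z_{f_y,\rho\xi_y}$ over $I\times[\rho_0,\infty)$.
\end{proposition}

\begin{proof}
Cover $\cM$ by small balls $O$, each having an angle $\theta$ that is
admissible on its closure. By Lemma~\ref{lem:theta}, an adapted germ at any
point of $O$ is $\theta$-adapted, say equal to $\sigma(E,w)$. The thimble
classes are constant on $O$. By (T4), $w$ extends continuously to
$O\times[\rho_1,\infty)$ for some $\rho_1$, and~\eqref{eq:logs} holds
uniformly. After increasing $\rho_1$, Lemma~\ref{lem:chart} gives a lift
over this set that is adapted at every point of $O$. The extension is unique
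by uniqueness of lifts.

Adapted germs therefore form a covering space of $\cM$, and our germ extends
to a section over $I$. Subdivide $I$ into finitely many cubes, each mapping
into one ball, and let $\rho_0$ be the largest of the resulting $\rho_1$.
The lifts over the small cubes glue by uniqueness.
\end{proof}

\subsection{One variable}

The form $e^{-u^d-su}du$ gives $\C$ a flat metric. Its completion has $d$
additional points, at the ends of the rays $\zeta^j\R_{\ge0}$. A
\emph{saddle connection} is a straight segment between two of them, and any
two of them are joined by a shortest path made of saddle connections.

\begin{proposition}[Haiden--Katzarkov--Kontsevich]\label{prop:hkk}
The charges $Z_{u^d,s}$, $s\in\C$, have a lift $\sigma^1_s$ to $\Stab(\cQ)$
such that every saddle connection is the class of a stable object.
The condition $\sigma^1_0$ is of Gepner type $(\tau,2/d)$.
\end{proposition}

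This is the main theorem of~\cite{HKK} for the disc with $d$ marked boundary
intervals, whose Fukaya category is $\cQ$. Indecomposable objects are graded
arcs between distinct ends, $k(j)$ is the arc $\delta_j$, and $\tau$ acts on
arcs by the rotation $u\mapsto\zeta u$. For $s=0$ this rotation multiplies
the form by $\zeta$, which gives the last assertion.

\begin{lemma}\label{lem:onevar}
If the $d-1$ critical values of $u^d+\xi u$ have distinct real parts, then
the germ $\sigma^1_{\rho\xi}$ is adapted.
\end{lemma}

\begin{proof}
Take $\theta$ near $\pi/2$, so that $\Re c_1>\cdots>\Re c_\mu$. Each thimble
is an arc between distinct ends, so it is the class of an indecomposable
object $E_i$. In $\Db(A_{d-1})$, the graded Hom space between two
indecomposables has dimension at most one. Thus $E$ is exceptional by (T2).
It is full, since an indecomposable in its orthogonal would have class zero.

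Define the \emph{level} of an indecomposable $A$ to be the least $i$ with
$[A]\in\operatorname{span}(\Delta_1,\ldots,\Delta_i)$. Then $A$ lies in
$\cQ_i=\langle E_1,\ldots,E_i\rangle$, and the coefficient of $\Delta_i$ in
$[A]$ is $\chi(E_i,A)=\pm1$. There are finitely many indecomposables up to
shift, so (T4) gives, uniformly in $A$,
\begin{equation}\label{eq:level}
 Z(A)=\chi(E_i,A)Z(\Delta_i)(1+o(1)).
\end{equation}

Fix a large $\rho$. Choose $a$ at distance at least $1/(2\mu)$ from all
$\arg Z(\Delta_i)/\pi$ modulo $\Z$, and let $\cA=\cP((a,a+1])$ be the heart
of $\sigma^1_{\rho\xi}$. By~\eqref{eq:level}, the additive function
$\Im(e^{-i\pi a}Z)$ is at least a fixed multiple of $|Z(\Delta_l)|$ on
indecomposables of $\cA$ of level $l$. In particular $\cA$ has finite
length, and its simple objects form a basis of $\Gamma$.

The $i$th thimble has flat length
$O(\lambda^{1/d}e^{-\lambda\Re c_i})$, which is $o(|Z(\Delta_l)|)$ for
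$l>i$. The shortest path between its ends expresses $\Delta_i$ as a sum of
classes of stable objects whose masses are at most this length. Shift these
objects into $\cA$. By the preceding paragraph, their simple factors have
level at most $i$. So for every $i$, the simple objects of level at most $i$
span $\operatorname{span}(\Delta_1,\ldots,\Delta_i)$. There is therefore
exactly one simple object $S_i$ of each level.

Let $p_i$ be the integer for which there is a nonzero map
$E_i[p_i]\to S_i$. Its cone $K_i$ lies in $\cQ_{i-1}$. By induction, $\cQ_i$
is generated by $S_1,\ldots,S_i$. Since $\Hom(E_i[p_i],S_j[m])=0$ for
$j\le i$ and $m<0$, the object $E_i[p_i]$ has no $\cA$-cohomology in
positive degrees. Thus $E_i[p_i]$ and $K_i$ lie in the aisle
$\cP((a,\infty))$. In particular, $K_i$ is an iterated extension of objects
$S_j[m]$ with $j<i$ and $m\ge0$. A second induction shows that the aisle is
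the extension closure of the $E_i[m]$ with $m\ge p_i$.

By~\eqref{eq:level} for $S_i$, there is a logarithm $w_i$ of $Z(\Delta_i)$
with $a<\Im w_i/\pi+p_i<a+1$. Hence $\sigma^1_{\rho\xi}=\sigma(E,w)$ for our
value of $\rho$. Continue $w$ to larger $\rho$. The real parts keep it in
$\cW(E)$, so the equality persists by uniqueness of lifts.
\end{proof}

\subsection{The Fermat polynomial}

\begin{proposition}\label{prop:fermat}
The charges $Z_{F,\xi}$, $\xi\in\C^N$, have a lift $\Sigma_\xi$ to
$\Stab(\cT)$ with the following properties. For some $(F,\xi^0)\in\cM$, the
germ $\Sigma_{\rho\xi^0}$ is adapted and is glued from a separated
collection. The condition $\Sigma_0$ is of Gepner type $(\tau_j,2/d)$ for
every $j$.
\end{proposition}

\begin{proof}
The critical values of $u^d+su$ are the vertices of a regular
$(d-1)$-gon of radius proportional to $|s|^{d/(d-1)}$. Those of
$F+\xi\cdot u$ are sums of such vertices. Choose
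$0<|\xi^0_1|\ll\cdots\ll|\xi^0_N|$, so that the whole torus
$|\xi_j|=|\xi^0_j|$ lies in $\cM$. Choose the arguments so that, in each
factor, the critical values have distinct real parts and distinct imaginary
parts.

Take a small admissible $\theta$. By Lemmas~\ref{lem:onevar}
and~\ref{lem:theta}, we have
$\sigma^1_{\rho\xi_j^0}=\sigma(E^j,w^j(\rho))$, where the critical values are
now ordered by decreasing imaginary part. By~\eqref{eq:logs}, each
$(E^j,w^j(\rho))$ is separated for large $\rho$. So is their external product
$(E,w(\rho))$. The thimbles of $F+\xi^0\cdot u$ are the products of the
thimbles of its summands, and their order refines the product order. Thus
$\sigma(E,w(\rho))$ is an adapted germ at $(F,\xi^0)$.

Fix a large $\rho$, and put $D_j=\{|\xi_j|\le\rho|\xi_j^0|\}$. Apply
Lemma~\ref{lem:product} to the product of the collections $(E^l,w^l(\rho))$,
$l\ne j$, and to the family $\sigma^1_s$ in the $j$th factor. This gives a
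lift over the line through $\rho\xi^0$ parallel to the $j$th axis, with value
$\sigma(E,w(\rho))$ at $\rho\xi^0$.

Parametrize the torus $\prod_j\partial D_j$ by the cube $[0,2\pi]^N$, with
the origin mapping to $\rho\xi^0$. Proposition~\ref{prop:spread} gives a lift
over this cube. On the $j$th edge through the origin it agrees with the lift
over the $j$th line, so it has equal values at the two ends of that edge. By
uniqueness it agrees on opposite faces, and so descends to the torus.

Now apply Proposition~\ref{prop:fill} for $j=1,\ldots,N$ in turn, with
\[
 D=D_j,\qquad P=\prod_{l<j}D_l\times\prod_{l>j}\partial D_l.
\]
The $j$th line provides the initial disc. We obtain a lift over
$\prod_jD_j$. By uniqueness, it equals $\sigma(E,w(\rho'))$ at
$\rho'\xi^0$ for all large $\rho'\le\rho$. The lifts for different $\rho$
therefore agree, and define $\Sigma$ on $\C^N$.

On the hyperplane $\xi_j=0$, the functor $\tau_j$ multiplies the charge by
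$\zeta$. So the slicings $\phi\mapsto\tau_j\cP_\xi(\phi-2/d)$ give a second
lift over this hyperplane. By Proposition~\ref{prop:hkk} and
Lemma~\ref{lem:product}, it agrees with $\Sigma$ where the hyperplane meets
the $j$th line. Hence it agrees with $\Sigma$ at $\xi=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:osc}]
Let $f_y$, $0\le y\le1$, be a path in $\tU$ starting at $F$. The set $\cM$
is open and has nonempty path connected fibers. After letting the path pause
finitely many times, we can therefore choose a path $\xi_y$ starting at
$\xi^0$ with $(f_y,\xi_y)\in\cM$.

By Proposition~\ref{prop:spread}, for large $\rho$ the charges at
$(f_y,\rho e^{i\vartheta}\xi_y)$ have a lift over
$(y,\vartheta)\in[0,1]\times[0,2\pi]$ starting at $\Sigma_{\rho\xi^0}$. For
$y=0$ it equals $\Sigma$. By uniqueness, its values at $\vartheta=0$ and
$\vartheta=2\pi$ then agree for all $y$. Proposition~\ref{prop:fill} extends
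it over the discs $s\mapsto(f_y,s\rho\xi_y)$, $|s|\le1$. Setting $s=0$
gives a lift of $Z_{f_y}$ starting at $\Sigma_0$.

Every path from $F$ thus lifts, and $\tU$ is simply connected. The monodromy
theorem for local homeomorphisms of Hausdorff spaces gives a lift over $\tU$.

The functor $\tau_1\cdots\tau_N$ acts on $\Gamma$ by $u\mapsto\zeta u$. This
map preserves every $f$, so it commutes with parallel transport and
multiplies $Z_f$ by $\zeta^N$. The Gepner property holds at $F$, and hence
everywhere by uniqueness of lifts.

Finally, a condition glued from a separated collection has finitely many
stable objects up to shift, so it satisfies a mass--Hom bound. Our conditions
lie in the same connected component as $\Sigma_{\rho\xi^0}$. By (S1), any two
mass functions in a component have bounded ratio.
\end{proof}

\section{Deformation along the mirror pencil}\label{sec:mirror}

From now on $d=N\ge5$. Put $\mathbf1=e_1+\cdots+e_N$ and
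\[
 \bL=\Z^N/\langle Ne_i-Ne_j\rangle,\qquad \eta=Ne_1,\qquad
 \kappa=\mathbf1-\eta,\qquad \overline\bL=\bL/\langle\kappa\rangle .
\]
The element $\kappa$ has order $N$. With $\deg x_j=e_j$, the polynomial
\[
 W_t=x_1^N+\cdots+x_N^N+t\,x_1\cdots x_N
\]
is $\overline\bL$-homogeneous of degree $\eta$. The mirror pencil consists of
the stacks
\[
 Y_t=[\{W_t=0\}/G]\subset[\Pj^{N-1}/G],\qquad
 G=\{g\in\mu_N^N:g_1\cdots g_N=1\}/\mu_N .
\]
When $Y_t$ is smooth, Orlov's theorem~\cite{Orlov}, in its equivariant
form~\cite[Theorem~6.13]{BFK1}, gives an equivalence
$\MF^{\overline\bL}(W_t)\simeq\Db(Y_t)$. It takes the shifted residue field
$k(\ell)$ to the restriction of an object $B_\ell$ on $[\Pj^{N-1}/G]$ that is
defined over $\Q$ and independent of $t$. Explicitly, truncating the Koszul
complex gives $B_\ell=\Omega^{j-1}_{\Pj^{N-1}}(\ell)[j]$ when
$j=\sum\ell_i$ lies in $[1,N]$, and $B_{\ell+\eta}=B_\ell[2]$.
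Let $\Gamma^0\subset\Gamma$ be the sublattice fixed by $u\mapsto\zeta u$.

\begin{theorem}\label{thm:mirror}
Let $\mathbb K$ be an algebraically closed field of characteristic zero with
the cardinality of $\C$, and let $t\in\mathbb K$ be transcendental over $\Q$.
There is a homomorphism $v:K_0(\Db(Y_t))\to\Gamma^0$ such that
\begin{equation}\label{eq:v}
 \chi(\delta_\ell,v(E))=\chi(B_\ell,E),\qquad
 v(B_\ell)=\sum_{j=0}^{N-1}\delta_{\ell+j\mathbf1}.
\end{equation}
The charges $Z_f|_{\Gamma^0}$, $f\in\tU$, have a lift to $\Stab(\Db(Y_t))$
whose members satisfy a mass--Hom bound.
\end{theorem}

We first treat the member $t=0$ over $\C$, and then deform.

\begin{lemma}\label{lem:special}
The conclusions of Theorem~\ref{thm:mirror} hold for $\Db(Y_0)$ over $\C$.
\end{lemma}

\begin{proof}
The Thom--Sebastiani theorem~\cite[Corollary~2.40]{BFK2} identifies $\cT$
with $\MF^{\bL}(W_0)$, matching the objects $k(\ell)$ and taking $\tau_j$ to
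the shift by $e_j$. Let $q:\bL\to\overline\bL$ be the projection. Coarsening
the grading gives a functor $q_*:\cT\to\MF^{\overline\bL}(W_0)$, with right
adjoint $(q^*M)_\ell=M_{q(\ell)}$. We have
\[
 q^*q_*E=\bigoplus_{j=0}^{N-1}E(j\kappa),
\]
and every $M$ is a direct summand of $q_*q^*M$. Put $v(M)=[q^*M]$. This class
lies in $\Gamma^0$, and~\eqref{eq:v} follows from adjunction and the
displayed formula.

We use \cite[Lemma~5.1]{ALT}, a version of Polishchuk's induction
theorem~\cite{Pol}. It concerns a dg functor $q_*$ between smooth proper
categories whose image split-generates, with right adjoint $q^*$. If
$q^*q_*\cP(\phi)\subset\cP([\phi,\infty))$ for all $\phi$, then $Z\circ q^*$
and the subcategories $\{M:q^*M\in\cP(\phi)\}$ form a stability condition.
The functor $q^*$ preserves HN filtrations, and the support property and
mass--Hom bounds are inherited.

The shift by $\kappa$ is $\tau_1\cdots\tau_N[-2]$. It preserves every slice
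of every condition in Theorem~\ref{thm:osc}, so the hypothesis holds. The
induced family is continuous because $q^*$ preserves phases and masses.
\end{proof}

It is known that stability conditions pass from a special fiber to the
generic fiber; see the account in~\cite{BMS}. We need an explicit description
of the result, so we give a proof by Langton's method~\cite{Langton}.

Let $R=\C[[t^{1/e}]]$, with fraction field $K$. Let $\cY$ be the smooth proper
stack over $R$ defined by $W_t$, and let $i:Y_0\to\cY$ be its special fiber.
Every object of $\Db(\cY_K)$ has the form $E_K$ for a \emph{model}
$E\in\Db(\cY)$. We have $\chi(B_\ell,E_K)=\chi(B_\ell,i^*E)$, and the Euler
form on $\Gamma$ is nondegenerate. So $v(E_K)=v(i^*E)$ is a well-defined
class map satisfying~\eqref{eq:v}.

\begin{proposition}\label{prop:langton}
Let $(Z,\cP)$ be a stability condition on $\Db(Y_0)$ with respect to $v$.
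Then $Z$ and
\[
 \cP_K(\phi)=\{E_K:\ E\in\Db(\cY),\ i^*E\in\cP(\phi)\}
\]
form a stability condition on $\Db(\cY_K)$. For any model $E$, the HN phases
of $E_K$ lie between the extreme HN phases of $i^*E$.
\end{proposition}

\begin{proof}
The conditions on the charge and the support property are immediate.
Semicontinuity gives
\begin{equation}\label{eq:semi}
 \dim_K\Hom(E_K,E'_K)\le\dim_\C\Hom(i^*E,i^*E'),
\end{equation}
which proves the vanishing of morphisms. It remains to construct HN
filtrations with the stated bound. Let $E$ be a model of a nonzero object.
By properness, every model of this object has nonzero restriction to $Y_0$.

\smallskip
\noindent\emph{Elementary modifications.}
Let $A\to i^*E\to B$ be the triangle in which $A$ is the first HN factor, of
phase $\phi$. Let $E'$ be the fiber of $E\to i_*B$. It is another model of
$E_K$. The counit $i^*i_*B\to B$ has fiber $B[1]$, so the octahedral axiom
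gives a triangle
\[
 B\longrightarrow i^*E'\longrightarrow A,
\]
and $i^*E'\to i^*E$ is the composition $i^*E'\to A\to i^*E$. The phases of
$i^*E'$ thus lie between the extreme phases of $i^*E$, and by (S3) its mass
is no larger.

Suppose that the first HN factor $A'$ of $i^*E'$ again has phase $\phi$. Let
$A''$ be the kernel of $A'\to A$ in $\cP(\phi)$. The map $A''\to i^*E'$
factors through $B$, so it is zero. But
$\Hom(A'',A')\to\Hom(A'',i^*E')$ is injective, so $A''=0$.

Iterating gives models $E_0\leftarrow E_1\leftarrow\cdots$, with first
factors $A_m$. The pairs $(\phi(A_m),|Z(A_m)|)$ are lexicographically
nonincreasing. They take finitely many values, since phases and masses are
bounded. After discarding finitely many terms, all the maps
$A_{m+1}\to A_m$ are therefore isomorphisms.

\smallskip
\noindent\emph{The limit.}
Let $\widehat A$ be the homotopy limit of the $E_m$ in the quasi-coherent
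derived category of $\cY$. The functor $i^*$ has the left adjoint $i_*[-1]$,
so it preserves homotopy limits. The maps $i^*E_{m+1}\to A_m\to i^*E_m$
interleave the tower $(i^*E_m)$ with a tower of isomorphisms. Hence
$i^*\widehat A\to i^*E_0$ is isomorphic to $A_0\to i^*E_0$.

We claim that $\widehat A\in\Db(\cY)$. Forget the $G$-action and push forward
to $\Pj^{N-1}_R$. Each $\mathrm R\Gamma(\widehat A(j))$ is a homotopy limit
of perfect $R$-complexes, so it is derived complete. Its reduction has
finite-dimensional total cohomology, so it is perfect by Nakayama's lemma for
derived complete modules. Beilinson's resolution of the diagonal now proves
the claim.

Thus $\widehat A_K\in\cP_K(\phi(A_0))$. The restriction to $Y_0$ of the cone
of $\widehat A\to E_0$ has phases less than $\phi(A_0)$, and its mass is that
of $i^*E_0$ minus $|Z(A_0)|$. By the support property, the masses of nonzero
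objects have a positive lower bound. Repeating the construction with this
cone therefore ends after finitely many steps and gives the HN filtration
of $E_K$. No step enlarges the interval of phases.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mirror}]
First take the field of Puiseux series
$\mathbb K=\bigcup_e\C((t^{1/e}))$. Apply Proposition~\ref{prop:langton} to
the conditions of Lemma~\ref{lem:special}, for every $e$. Replacing $e$ by a
multiple does not change the restriction of a model to $Y_0$, so it preserves
classes, semistability, and phases. Every object over $\mathbb K$ is defined
at a finite stage, and Hom spaces commute with field extension. The unions of
the slices therefore define stability conditions on $\Db(Y_t)$.

By the last assertion of Proposition~\ref{prop:langton}, the construction does
not increase the distance between slicings. So we obtain a continuous lift.
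For the mass--Hom bound, fix a model of $A$. If $E$ is semistable, choose a
model with semistable restriction and use~\eqref{eq:semi} in every degree.
For arbitrary $E$, sum over the HN factors.

Any other $\mathbb K$ as in the theorem is an algebraically closed extension
of $\Q(t)$ with the same transcendence degree as the Puiseux field. The two
fields are therefore isomorphic over $\Q(t)$. Since $Y_t$ and the $B_\ell$
are defined over $\Q(t)$, an isomorphism induces an exact equivalence of the
derived categories that preserves the $B_\ell$ and the dimensions of Hom
spaces. We transport the lift along it.
\end{proof}

\section{Passage to the Fukaya category}\label{sec:fukaya}

Let $X=X_F$, and let $g_j$ be the automorphism $u_j\mapsto\zeta u_j$. It
multiplies $\Omega_F$ by $\zeta$, so it acts on graded Lagrangians if we add
$2/N$ to the grading. Both $g_j^N$ and $g_1\cdots g_N$ act as $[2]$. We thus
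obtain an action $\ell\mapsto g^\ell$ of $\overline\bL$.

\subsection{Sheridan's spheres}

Let $r_+(z)$ be the branch of $z^{1/N}$ on the closed upper half-plane with
$0\le\arg z\le\pi$. Let $r_-(z)$ be the branch on the closed lower half-plane
with $\pi\le\arg z\le2\pi$. Put
\[
 S^n=\{x\in\R^N:\textstyle\sum x_j=0,\ |x|=1\}.
\]
Sheridan~\cite[Section~2.2]{ShPants} perturbs the map $x\mapsto[x]$ to a
Lagrangian immersion of $S^n$ into
$\{\sum z_j=0,\ z_1\cdots z_N\ne0\}\subset\Pj^{N-1}$. The perturbation pushes
each coordinate into the upper half-plane where it is close to zero. The
lifts of this immersion under $z_j=u_j^N$ are embedded Lagrangian spheres in
$X$. Letting the perturbation tend to zero, we see that one lift $L_0$ is
homotopic in $X$ to
\begin{equation}\label{eq:sphere}
 S^n\longrightarrow X,\qquad x\longmapsto[r_+(x_1):\cdots:r_+(x_N)].
\end{equation}
Choose a grading of $L_0$, and put $L_\ell=g^\ell L_0$. Let $r\in\Lambda$ be
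the Novikov parameter.

\begin{theorem}[Sheridan]\label{thm:hms}
For $N\ge5$ there is an enhanced equivalence
\[
 \Phi:\cF(X)\xrightarrow{\ \sim\ }\MF^{\overline\bL}(W_{1/r})\simeq\Db(Y_{1/r}),
\]
linear with respect to an automorphism of $\Lambda$. For a fixed sign
$\epsilon$, it takes each $L_\ell$ to a shift of $k(\epsilon\ell)$.
\end{theorem}

See \cite[Section~1.2]{ShCY}. The statement about objects is the graded
quasi-isomorphism between the two generating subcategories from which the
equivalence is built. We allow the sign $\epsilon$ in order to be independent
of conventions. This includes passing to the opposite category, since the
category of matrix factorizations is self-dual.

Sheridan proves the equivalence for the category split-generated by the
$L_\ell$ in his relative Fukaya category over $\Lambda$. To identify this with
the full Fukaya category, he uses the split-generation criterion
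of~\cite{AFOOO} and assumes that the relative category embeds in the full one.
We need no foundational input beyond his. A reader who does not wish to grant
that comparison may take $\cF(X)$ to be the category split-generated by the
$L_\ell$; the arguments below are unchanged.

\begin{lemma}\label{lem:sign}
We have $\epsilon=1$, and after composing $\Phi$ with a shift,
$\Phi(L_\ell)\simeq k(\ell)$ for all $\ell$.
\end{lemma}

\begin{proof}
Write $\Phi(L_\ell)=k(\epsilon\ell)[m_\ell]$ for $\ell\in\Z^N$. The graded
space $\Hom^\bullet(k(\epsilon\ell+\epsilon e_j),k(\epsilon\ell))$ is
finite-dimensional and independent of $\ell$. It is nonzero: the variable
$x_j$ gives a nonzero class for $\epsilon=1$, and Serre duality gives one for
$\epsilon=-1$. By symmetry, the graded space
$\Hom^\bullet(L_{\ell+e_j},L_\ell)$ is also independent of $\ell$. So
$m_{\ell+e_j}-m_\ell$ is a constant $\nu_j$. The relation
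$L_{\ell+Ne_j}=L_\ell[2]$ gives $2\epsilon+N\nu_j=2$. Since $N$ does not
divide $4$, we get $\epsilon=1$ and $\nu_j=0$.
\end{proof}

\subsection{Periods}

\begin{lemma}\label{lem:periods}
With a sign independent of $\ell$ and of $f\in\tU$,
\[
 \int_{[L_\ell]}\Omega_f=\pm\frac N{2\pi i}\,Z_f(\delta_\ell).
\]
The classes $[L_\ell]$ span the primitive homology
$H_n(X,\Q)_{\mathrm{prim}}$.
\end{lemma}

\begin{proof}
We first identify $[L_0]$. Let $X_\infty=X\cap\{u_N=0\}$. Normalizing
$u_N=e^{\pi i/N}$ identifies its complement with
$X^\circ=\{\sum_{j<N}u_j^N=1\}$. Let $A=\{x\in\R^{N-1}:\sum x_j=1\}$. For a
sign vector $\alpha\in\{\pm\}^{N-1}$, the proper map
$x\mapsto(r_{\alpha_j}(x_j))_j$ from $A$ defines a Borel--Moore cycle
$A_\alpha$ in $X^\circ$. We have $r_-=r_+$ on the negative reals and
$r_-=\zeta r_+$ on the positive reals. Hence
\[
 \sum_\alpha\Bigl(\prod_j\alpha_j\Bigr)A_\alpha=\prod_{j<N}(1-g_j)\,T=:\Pi,
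\]
where $T$ is the simplex of nonnegative real points of $X^\circ$. The compact
cycle $\Pi$ is Pham's cycle~\cite{Pham65}.

If $\alpha_j=+$ and $\alpha_l=-$, the map defining $A_\alpha$ extends properly
to $A+i\R_{\ge0}(e_j-e_l)$, so $A_\alpha$ is a boundary. Therefore $\Pi$ is
homologous to $A_{+\cdots+}+(-1)^{N-1}A_{-\cdots-}$. These two terms are the
hemispheres $x_N<0$ and $x_N>0$ of~\eqref{eq:sphere}, with the correct
relative sign. Indeed, $e^{\pi i/N}r_+(-x)=r_-(x)$ for real $x$, and the
antipodal map of $S^n$ has degree $(-1)^{N-1}$. Thus $[L_0]=\pm\Pi$ in
$H_n(X,X_\infty)$. Primitive cohomology classes restrict to zero on
$X_\infty$, so they have the same integrals over $[L_0]$ and $\pm\Pi$.

Let $b\in\Z_{>0}^N$ with $\sum b_j=(m+1)N$, and put $\beta_j=b_j/N$. Consider
the primitive class
$\omega_b=\Res(m!\,u^{b-\mathbf1}\Omega_0/F^{m+1})$ and the numbers
\[
 J(b_j)=\int_{\delta_0}u^{b_j-1}e^{-u^N}du
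       =\frac{\zeta^{b_j}-1}{N}\,\Gamma(\beta_j),
\]
where $\Gamma(\cdot)$ is Euler's function. In our chart
$\Omega_0=\pm u_N\,du_1\cdots du_{N-1}$. The residue of a pole of order $m+1$
is computed by differentiating $m$ times the Gelfand--Leray integral over the
level set $\sum_{j<N}u_j^N=y$. That integral is a Dirichlet integral. Since
$\sum_{j<N}\beta_j=m+1-\beta_N$, we obtain
\[
 \int_\Pi\omega_b
 =\pm e^{\pi i\beta_N}\prod_{j<N}J(b_j)\cdot
   \frac{d^m}{dy^m}\frac{y^{m-\beta_N}}{\Gamma(m+1-\beta_N)}\bigg|_{y=1}
 =\pm\frac{e^{\pi i\beta_N}}{\Gamma(1-\beta_N)}\prod_{j<N}J(b_j),
\]
with a sign independent of $b$. The reflection formula gives
$e^{\pi i\beta_N}/\Gamma(1-\beta_N)=NJ(b_N)/(2\pi i)$. Also, $g^\ell$
multiplies $\omega_b$ by $\zeta^{\ell\cdot b}$. Therefore
\begin{equation}\label{eq:moments}
 \int_{[L_\ell]}\omega_b
 =\pm\frac N{2\pi i}\,\zeta^{\ell\cdot b}\prod_{j=1}^NJ(b_j)
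 =\pm\frac N{2\pi i}\int_{\delta_\ell}u^{b-\mathbf1}e^{-F}du .
\end{equation}
Differentiate the two sides of the asserted identity at $f=F$, in the
directions of $m$ monomials with product $u^{b-\mathbf1}$. The results are
$(-1)^m$ times the two sides of~\eqref{eq:moments}. So the two holomorphic
functions on $\tU$ have the same Taylor series and are equal.

Lagrangian classes are primitive. By Griffiths' theorem~\cite{Griffiths}, the
$\omega_b$ with $1\le b_j\le N-1$ form a basis of primitive cohomology. They
transform by distinct characters of the $g^\ell$, and by~\eqref{eq:moments}
their integrals over $[L_0]$ are nonzero. So no nonzero primitive class
vanishes on all the $[L_\ell]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The field $\Lambda$ is algebraically closed and has the cardinality of $\C$,
and $1/r$ is transcendental over $\Q$. Theorems~\ref{thm:mirror}
and~\ref{thm:hms} give a class map $v:K_0(\cF(X_F))\to\Gamma^0$ and a lift of
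the charges $Z_f$ to $\Stab(\cF(X_F))$, with mass--Hom bounds. The lift is
holomorphic because the charges are. By Lemma~\ref{lem:sign},
formula~\eqref{eq:v} holds with $L_\ell$ in place of $B_\ell$. In particular,
$v$ is numerical and the $v(L_\ell)$ span $\Gamma^0_\Q$.

The Euler characteristic of Floer cohomology is the intersection number, up to
a sign depending only on $n$. So for every brane $L$,
\[
 \chi(\delta_\ell,v(L))=\chi(L_\ell,L)=\pm[L_\ell]\cdot[L].
\]
The Euler form on $\Gamma$ and the intersection form on primitive homology are
nondegenerate, and the $[L_\ell]$ span the latter. Hence a rational
combination of branes is killed by $v$ exactly when its homology class
vanishes. We obtain an isomorphism
$\Gamma^0_\Q\simeq H_n(X_F,\Q)_{\mathrm{prim}}$ taking $v(L)$ to $[L]$ for
every brane $L$. This is the class map of the theorem.

By~\eqref{eq:v} and Lemma~\ref{lem:periods},
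\[
 Z_f(v(L_\ell))=NZ_f(\delta_\ell)=\pm2\pi i\int_{[L_\ell]}\Omega_f .
\]
By linearity, $Z_f(v(L))=\pm2\pi i\int_{[L]}\Omega_f$ for every brane $L$.
Acting by a fixed element of $\C$ removes the constant and gives the family
$\sigma_f$.

Finally, let $X$ and $\Omega$ be as in the theorem, and choose $f$ with
$(X,\Omega)=(X_f,\Omega_f)$. Since $b_2(X)=1$, we may rescale the K\"ahler
form into the Fubini--Study class. This only changes $\cF(X)$ by an
automorphism $r\mapsto r^c$ of $\Lambda$. Moser's theorem, applied along a
path from $F$ to $f$, gives a symplectomorphism $X_F\to X$ that is compatible
with gradings and induces parallel transport on homology. It carries
$\sigma_f$ to a condition on $\cF(X)$ with period charge $\Omega$.
\end{proof}

\subsection{Moduli of semistable branes}

\begin{proof}[Proof of Corollary~\ref{cor:moduli}]
Halpern-Leistner and Robotis prove the assertion for any numerical stability
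condition with a mass--Hom bound on a smooth, proper, idempotent-complete dg
category over $\C$ \cite[Theorem~2.35 and Proposition~2.41]{HLR}. The field
$\Lambda$ is isomorphic to $\C$, and $\cF(X)$ is such a category by
Theorem~\ref{thm:hms}. Theorem~\ref{thm:main} supplies the hypotheses
on $\sigma$.
\end{proof}

\end{document}
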